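\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lc}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}

\title{Two periodic billiard trajectories in nonconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C83, 37J46, 58E05}

\begin{document}

\begin{abstract}
We combine a nonsmooth deformation theory for loops that meet an obstacle with
$\Z_p$-equivariant minimax to prove that every bounded $C^2$ domain of $\R^n$,
$n\ge2$, contains at least two geometrically distinct periodic billiard
trajectories. No convexity, nondegeneracy or transversality is assumed. This
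improves the existence theorem of Benci and Giannoni.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain with $C^2$ boundary. A
\emph{billiard trajectory} is a nonconstant piecewise affine curve in
$\overline\Omega$, of constant speed, which changes direction only on
$\partial\Omega$, where the tangential component of its velocity is preserved and
the normal component changes sign. The changes of direction are its
\emph{bounces}. Between two bounces the curve may be tangent to $\partial\Omega$;
such a \emph{grazing} contact is not a bounce (cf.\ \cite{Ir}). Two periodic
trajectories are \emph{distinct} if their images differ. A trajectory is
determined by any of its oriented segments, so the periodic trajectories with a
given image are, up to an affine change of time, the iterates of a \emph{prime}
one $\gamma$. We write $b(\gamma)\ge2$ for the number of bounces of $\gamma$ in
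one period. If $b(\gamma)=2$, then $\gamma$ runs back and forth along a
\emph{double normal}, a segment orthogonal to $\partial\Omega$ at both ends.

This paper is concerned with the number of distinct periodic trajectories. For
convex $\Omega$ they are critical points of the perimeter of inscribed polygons,
and there is a rich theory which starts with Birkhoff \cite{Bi}; see
\cite{FT,Ka,Ku,Ma}. Without convexity a critical polygon may cross the exterior
of $\Omega$, and there may be no double normal at all. Benci and Giannoni
\cite{BG} proved in 1989 that \emph{one} periodic trajectory always exists, and
that it has at most $n+1$ bounces. Their theorem was refined by Albers and
Mazzucchelli \cite{AM} and by Irie \cite{Ir}.

The multiplicity results that we know of in the nonconvex case need further
hypotheses. Giamb\`o, Giannoni and Piccione \cite{GGP}, extending a theorem of
Bos \cite{Bos}, found $n$ double normals when $\overline\Omega$ is a disk in which
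no chord is orthogonal to the boundary at one end and tangent at the other.
Recently, Witt \cite{Wi} obtained infinitely many periodic trajectories in a
planar disk containing two intersecting double normals without grazing contacts,
under a condition on their lengths and on the curvatures at their ends. We show
that a second trajectory exists with no hypothesis.

\begin{teo}\label{thm:main}
Every bounded domain of $\R^n$, $n\ge2$, with $C^2$ boundary contains at least
two distinct periodic billiard trajectories.
\end{teo}

The first step of the proof is an inequality of independent interest.

\begin{teo}\label{thm:sum}
In every such domain
\[
\sum_\gamma\frac1{b(\gamma)}\ \ge\ \frac12,
\]
where the sum contains one prime periodic trajectory for each image.
\end{teo}

Theorem~\ref{thm:sum} leaves only one case to exclude, that of a single double
normal. This segment may be degenerate and grazing at the same time, and the
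iteration theory of Gromoll and Meyer \cite{GM} is then unavailable. Our argument
never computes the local homology of an iterate. It rests on:
\begin{itemize}
\item a deformation theory for the energy of loops which are required to meet the
exterior of $\overline\Omega$;
\item a sequence of $\Z_p$-equivariant minimax values, for a large prime $p$.
\end{itemize}
For fixed $p$ the sequence is bounded. We prove that, if there were only one
trajectory, each level could be attained only finitely many times. A double
normal of locally minimal length needs a separate argument.

Several ideas come from earlier work. One-sided variations along the boundary are
the basic tool for geodesics with obstacle \cite{MS,GGP}; here the constraint has
the opposite sign, and it produces corners instead of $C^1$ curves. The topology
of the loops that reach the boundary was related to billiards by Irie \cite{Ir},
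through the penalization method of \cite{BG}. Theorem~\ref{thm:sum} and its proof
are modelled on the resonance inequality of Ekeland and Hofer \cite{EH}; see also
\cite{GG}. The moving fronts of Lemma~\ref{lem:coarse} are Bangert's homotopy
\cite{Ba,BK}, which is also behind the treatment of degenerate maxima in
\cite{Hi,GHHM}. Fixed point sets of $\Z_p$ are applied to multiplicity questions
in \cite{CGG}, and Lemma~\ref{lem:slack} is in the spirit of the index estimates
of \cite{TTY}. Apart from standard algebraic topology, the proofs below are
self-contained.

We close with two comments. The penalized systems of \cite{AM,BG} are Reeb flows.
In dimension three these have two closed orbits \cite{CH}, while in arbitrary
dimension this is not known (see the introduction of \cite{Liu}). In any case,
distinct penalized orbits could converge to iterates of the same trajectory, and
we have not found Theorem~\ref{thm:main} in the literature even for $n=2$.
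Secondly, we do not decide whether there are always infinitely many periodic
trajectories.

\section{The variational framework}

\subsection{Geometry of $\Omega$}
Set $K=\R^n\setminus\overline\Omega$. Fix a $C^2$ function $\phi$ on $\R^n$ which
is negative on $\Omega$, positive on $K$, constant outside a compact set, and has
$\nabla\phi\ne0$ on $\partial\Omega$. There is $C_\phi>0$ such that
\begin{equation}\label{eq:taylor}
\phi(x+v)\ge\phi(x)+\nabla\phi(x)\cdot v-C_\phi|v|^2\qquad(x,v\in\R^n).
\end{equation}

\subsection{The loop space and the energy}
For $L>0$ let $\Lambda=H^1(\R/L\Z,\R^n)$ and
\[
E(y)=\int_0^L|\dot y|^2\,dt,\qquad \Lc(y)=\sqrt{L\,E(y)}.
\]
Rescaling time identifies these spaces and preserves $\Lc$; we take $L=1$ unless
another value is specified. The number $\Lc(y)$ is at least the length of $y$,
with equality at constant speed. We work in the open sets
\[
\Sigma=\{y\in\Lambda: y\text{ meets }K\},\qquad
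\Sigma^c=\{y\in\Sigma:\Lc(y)<c\},
\]
and we identify $K$ with the set of constant loops in $\Sigma$.

\subsection{Equivariant homology}
Let $p$ be an odd prime. The group $G=\Z_p$ acts on $\Lambda$, its generator
being the time shift by $L/p$. We write $H^G_*$ for Borel homology with
coefficients in $\mathbb F_p$, and $u\in H^2(BG;\mathbb F_p)$ for the Euler class
of the standard character. A class \emph{dies} in $X$ if its image in $H^G_*(X)$
is zero. A \emph{$G$-complex} is a finite simplicial complex with a simplicial
action that is free on points, hence on simplices. We recall two standard facts.
\begin{itemize}
\item Every class in $H^G_d(X,X_0)$ is the image of a class under an equivariant
map $(Y,Y_0)\to(X,X_0)$, where $Y$ is a $G$-complex of dimension at most $d$.
\item If $X$ maps equivariantly to $\mathbb C^r\setminus\{0\}$, with all weights
nonzero modulo $p$, then $u^r$ vanishes on $X$. Indeed, the Euler class of this
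representation is a nonzero multiple of $u^r$.
\end{itemize}

\begin{lem}\label{lem:cap}
Let $X_1,X_2\subset\Lambda$ be open and invariant, and suppose that $u^r$
vanishes on $X_2$. If $\zeta\in H^G_*(X_1)$ dies in $X_1\cup X_2$, then
$u^r\cap\zeta=0$ in $H^G_*(X_1)$.
\end{lem}

\begin{proof}
Write $\zeta=\partial w$ with
$w\in H^G_*(X_1\cup X_2,X_1)\cong H^G_*(X_2,X_1\cap X_2)$. Then $u^r\cap w=0$.
\end{proof}

The constructions that follow, up to the end of Section~\ref{sec:def}, are also
valid for the trivial group.

\subsection{Anchors}\label{sub:anchors}
\begin{defin}
Let $\kappa>0$. A finite set $T$ of times is a \emph{$\kappa$-anchor set} of a
curve $y$ if
\[
\phi(y(t))>\max\{0,\ \max(\phi\circ y)-\kappa\}\qquad\text{for all }t\in T.
\]
\end{defin}

Let $F\colon Y\to\Sigma$ be an equivariant map from a $G$-complex. For each vertex
$v$ choose, equivariantly, a time $t_v$ at which $\phi\circ F(v)$ is maximal. For
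a simplex $\sigma$ put $T_\sigma=\{t_v:v\in\sigma\}$; these are the
\emph{anchors} of $\sigma$, and $\#T_\sigma\le\dim\sigma+1$. Given $\kappa$, if
$Y$ has first been subdivided finely enough, then by uniform continuity $T_\sigma$
is a $\kappa$-anchor set of $F(x)$ whenever $x$ lies in a simplex containing
$\sigma$.

Let $\lambda_\sigma(x)$ be the coordinates of $x$ in the barycentric subdivision.
The simplices with $\lambda_\sigma(x)>0$ are totally ordered by inclusion, and we
call them the \emph{flag} of $x$. If $\sigma(x)$ is the smallest one, then
\begin{equation}\label{eq:flag}
\emptyset\ne T_{\sigma(x)}\subset T_\sigma\qquad\text{for every $\sigma$ in the
flag of $x$.}
\end{equation}
We will deform $F$ by attaching to each $\sigma$ a move that keeps its anchors in
$K$. By \eqref{eq:flag}, the moves along a flag have an anchor in common.

\begin{lem}\label{lem:contr}
Every map from a finite complex to $\Sigma$ is null-homotopic.
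\end{lem}

\begin{proof}
Choose anchors, a point $a\in K$, a time $t_0$ different from all the $t_v$, and a
smooth function $\psi$ with $\psi(t_0)=1$ that vanishes at all the $t_v$. Adding
$s\,(a-F(x)(t_0))\psi$, $0\le s\le1$, makes every loop pass through $a$ at time
$t_0$. Now contract linearly to the constant loop $a$.
\end{proof}

\section{Descents and billiard trajectories}

Let $J$ be a circle or a compact interval, of length $|J|$. A \emph{variation} on
$J$ is a pair $w=(V,\xi)\in H^1(J,\R^n)\times C^1(J,\R)$. If $J$ is an interval,
we require that $V$ vanish at the endpoints and $\xi$ near them. For $|\dot\xi|<1$
we put $y^w=(y+V)\circ(\mathrm{id}+\xi)^{-1}$, so that
\begin{equation}\label{eq:varied}
E(y^w)=\int_J\frac{|\dot y+\dot V|^2}{1+\dot\xi}\,dt.
\end{equation}
The corresponding first variation is
\[
dE(y)[w]=\int_J\big(2\,\dot y\cdot\dot V-|\dot y|^2\dot\xi\big)\,dt.
\]

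\begin{defin}\label{def:descent}
A variation $w$ is a \emph{$\kappa$-descent} for $(y,T)$ if:
\begin{itemize}
\item[(a)] $|V|,|\xi|,|\dot\xi|\le1$ and $\int_J|\dot V|^2\le|J|$;
\item[(b)] for each $t\in T$, either $V(t)=0$ or
$\phi(y(t))+\nabla\phi(y(t))\cdot V(t)\ge\kappa$;
\item[(c)] $dE(y)[w]\le-\kappa|J|$.
\end{itemize}
\end{defin}

\begin{prop}\label{prop:PS}
Let $(y_i)$ be bounded in $H^1(J,\R^n)$ and let $\kappa_i\to0$. Let $T_i$ be a
$\kappa_i$-anchor set of $y_i$ with at most $q$ points; if $J$ is an interval,
assume that the $T_i$ stay in a compact subset of its interior. Suppose that
$(y_i,T_i)$ has no $\kappa_i$-descent. Then a subsequence converges strongly in
$H^1$, and $T_i$ converges to a set $T$. The limit curve is either affine, or a
billiard trajectory whose bounce times lie in $T$.
\end{prop}

\begin{proof}
We may assume that $y_i\to y$ weakly and uniformly, and that $T_i\to T$. For
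$t\in T$ we have $\phi(y(t))=\max(\phi\circ y)\ge0$. Put $T_0=T$ if this maximum
is $0$, and $T_0=\emptyset$ otherwise. If $T_0\ne\emptyset$, then $y$ lies in
$\overline\Omega$.

Let $(W,\xi)$ be a variation with $\nabla\phi(y(t))\cdot W(t)>0$ on $T_0$. Let
$(V_i,0)$ be variations that are bounded in $H^1$ and tend to $0$ uniformly. For a
small fixed $\lambda>0$ and large $i$, the variation $\lambda(W+V_i,\xi)$
satisfies (a) and (b) for $(y_i,T_i)$ and $\kappa_i$. Hence it violates (c), and
\begin{equation}\label{eq:liminf}
\liminf_{i\to\infty}\,dE(y_i)[(W+V_i,\xi)]\ge0.
\end{equation}
Take $\xi=0$ and $V_i=y-y_i$; on an interval, subtract from $V_i$ the affine map
with the same boundary values. Scaling $W$ to zero, we get
$\liminf\int\dot y_i\cdot(\dot y-\dot y_i)\ge0$, so the convergence is strong.

Now \eqref{eq:liminf} gives $dE(y)[(W,\xi)]\ge0$ for every $\xi$ and every $W$
with $\nabla\phi(y)\cdot W\ge0$ on $T_0$. The case $W=0$ shows that $|\dot y|$ is
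constant. The case $\xi=0$ shows that $y$ is affine off $T_0$, and that at
$t\in T_0$ the jump of $\dot y$ is a multiple of $\nabla\phi(y(t))$. A nonzero
normal jump that preserves the speed is a reflection.
\end{proof}

\section{Deformation lemmas}\label{sec:def}

In the first lemma it is essential that the step size depends neither on $L$ nor
on the complex.

\begin{lem}\label{lem:def}
For $\kappa\in(0,1]$ and $C\ge1$ there is $s_0=s_0(\kappa,C,\phi)>0$ with the
following property. Let $F\colon Y\to\Sigma$ be an equivariant map from a
$G$-complex of dimension at most $d$, with $E\circ F\le CL$. Let
$Y_1\subset Y_2\subset Y$ be invariant, with $Y_1$ compact and $Y_2$ open. Suppose
that $(F(x),T)$ has a $\kappa$-descent whenever $x\in Y_2$ and $T$ is a
$\kappa$-anchor set of $F(x)$ with at most $d+1$ points. Then there is an
equivariant homotopy $F_s\colon Y\to\Sigma$, $0\le s\le s_0$, starting at $F$ and
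stationary off $Y_2$, such that:
\begin{itemize}
\item[(i)] $E\circ F_s\le E\circ F$ on $Y$, and
$E\circ F_s\le E\circ F-s\kappa L/4$ on $Y_1$;
\item[(ii)] $F_s(x)=F(x)^{(V,\xi)}$ with $|V|,|\xi|\le s$.
\end{itemize}
\end{lem}

\begin{proof}
Subdivide $Y$ and choose $\kappa$-anchors. Call $\sigma$ \emph{active} if all
simplices containing it lie in $Y_2$. For active $\sigma$, with barycenter
$x_\sigma$, choose equivariantly a $\kappa$-descent $w_\sigma$ for
$(F(x_\sigma),T_\sigma)$. We take the subdivision so fine that the flags of points
of $Y_1$ consist of active simplices, and that $w_\sigma$ is a $\kappa/2$-descent
for $(F(x),T_\sigma)$ whenever $\lambda_\sigma(x)>0$. The latter is possible
because (b) and (c) depend continuously on $y$, uniformly in the variations
satisfying (a). Put
\[
w(x)=\sum_{\sigma\text{ active}}\lambda_\sigma(x)\,w_\sigma,\qquad
F_s(x)=F(x)^{s\,w(x)}.
\]

Let $y=F(x)$ and $t\in T_{\sigma(x)}$. By \eqref{eq:flag} and (b), the vector
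part of $w(x)$ at $t$ is zero or has the form $\mu v$, with $0<\mu\le1$,
$|v|\le1$ and $\phi(y(t))+\nabla\phi(y(t))\cdot v\ge\kappa/2$. For small $s$,
\eqref{eq:taylor} gives
\[
\phi\big(y(t)+s\mu v\big)\ge(1-s\mu)\,\phi(y(t))+s\mu\kappa/2-C_\phi s^2\mu^2>0.
\]
So $F_s(x)\in\Sigma$. Next let $\ell\in[0,1]$ be the total weight of the active
simplices at $x$. Expanding \eqref{eq:varied} for $s\le1/2$, we find an absolute
constant $C'$ such that
\[
E(F_s(x))\le E(y)-s\ell\kappa L/2+C's^2\ell^2\,(E(y)+L).
\]
Since $\ell=1$ on $Y_1$, this gives (i) for small $s_0$. Property (ii) is clear.
\end{proof}

\begin{prop}\label{prop:def}
Let $c>0$, and let $\mathcal P$ be the set of periodic trajectories in $\Lambda$
of length $c$ with at most $d+1$ bounces. Let $U$ be an open invariant set
containing the uniform $\epsilon$-neighborhood of $\mathcal P$, for some
$\epsilon>0$. For all small $\delta>0$, every equivariant map
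$F\colon Y\to\Sigma^{c+\delta}$ from a $G$-complex of dimension at most $d$ is
equivariantly homotopic in $\Sigma$ to a map into $\Sigma^{c-\delta}\cup U$,
through maps $F_s$ with $E\circ F_s\le E\circ F$.
\end{prop}

\begin{proof}
There is $\kappa>0$ such that $(y,T)$ has a $\kappa$-descent whenever
$|\Lc(y)-c|<\kappa$, $\dist_\infty(y,\mathcal P)>\epsilon/3$, and $T$ is a
$\kappa$-anchor set of $y$ with at most $d+1$ points. Otherwise
Proposition~\ref{prop:PS} would give an element of $\mathcal P$ at positive
distance from $\mathcal P$. (Loops escaping to infinity can be translated back to
a bounded region where $\phi$ is constant.)

Apply Lemma~\ref{lem:def}, with $Y_2$ defined by these two inequalities on $F(x)$
and
\[
Y_1=\{x:\ |\Lc(F(x))-c|\le\delta,\ \dist_\infty(F(x),\mathcal P)\ge\epsilon/2\}.
\]
By (ii), loops move uniformly by at most $s+(c+1)\sqrt s$. Fix $s$ so that this
is less than $\epsilon/2$. Any $\delta<\kappa$ with $4c\delta<s\kappa/4$ will do.
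\end{proof}

\begin{cor}\label{cor:def}
Let $\zeta\in H^G_{d-1}(\Sigma^a)$, let $c$ be the infimum of the $c'\ge a$ such
that $\zeta$ dies in $\Sigma^{c'}$, and suppose that $a<c<\infty$. Then $\zeta$
does not die in $\Sigma^c$. For $U$ as above and small $\delta$, it dies in
$\Sigma^{c-\delta}\cup(U\cap\Sigma^{c+\delta})$. In particular, $c$ is the length
of a periodic trajectory with at most $d+1$ bounces.
\end{cor}

\begin{proof}
The first claim holds because chains have compact support. For the second, deform
a class of $H^G_d(\Sigma^{c+\delta},\Sigma^a)$ whose boundary is $\zeta$. If
$\mathcal P$ were empty, we could take $U=\emptyset$, contradicting the first
claim.
\end{proof}

\section{The minimax argument}

Let $z\in H_{n-1}(K)$ be the class of a large round sphere enclosing
$\overline\Omega$. The group acts trivially on $K$, so
$H^G_*(K)=H_*(K)\otimes H_*(BG)$. Choose generators $e_k\in H_{2k}(BG)$ with
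$u\cap e_{k+1}=e_k$, and define, for $k\ge0$,
\[
z_k=z\otimes e_k\in H^G_{n-1+2k}(K),\qquad
c_k=\inf\{c>0: z_k\text{ dies in }\Sigma^c\}.
\]
These numbers depend on $p$.

\begin{lem}\label{lem:bound}
We have $0<c_0\le c_1\le\cdots\le pR$, with $R$ independent of $p$. Each $c_k$ is
the length of a periodic trajectory with at most $n+2k+1$ bounces.
\end{lem}

\begin{lem}\label{lem:LS}
Suppose that the periodic trajectories of length $c_k$ with at most $n+2k+3$
bounces form finitely many orbits under time shifts, and that none of them is
fixed by $G$. Then $c_k<c_{k+1}$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:bound}]
Fix $a\in\Omega$. For small $c$, taking the mean value of a loop is an invariant
map $\Sigma^c\to\R^n\setminus\{a\}$, under which $z_0$ has nonzero image. So
$c_0>0$. Monotonicity follows from $u\cap z_{k+1}=z_k$.

By Lemma~\ref{lem:contr}, our sphere is null-homotopic in some $\Sigma^R$. The
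$p$-fold iteration of loops maps $\Sigma^R$ into the fixed point set of $G$ in
$\Sigma^{pR}$, and it is the identity on $K$. Hence every $z_k$ dies in
$\Sigma^{pR}$. The last statement is Corollary~\ref{cor:def}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LS}]
A loop that is not fixed by $G$ has a nonzero Fourier coefficient of order prime
to $p$. So $u$ vanishes on a small neighborhood $U$ of the given orbits. If
$c_{k+1}=c_k=c$, then $z_{k+1}$ dies in $\Sigma^c\cup(U\cap\Sigma)$, by
Corollary~\ref{cor:def}. By Lemma~\ref{lem:cap}, $z_k$ dies in $\Sigma^c$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
We may assume that the sum is finite. Then only finitely many prime trajectories
have a given number of bounces. Fix $k$ and a prime $p>n+2k+1$. A trajectory with
fewer than $p$ bounces is not fixed by $G$. Hence $c_0<\dots<c_k$, and these are
lengths of trajectories with at most $n+2k+1$ bounces. Counting iterates, we get
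\[
k+1\le\sum_\gamma\frac{n+2k+1}{b(\gamma)}.
\]
Now let $k\to\infty$.
\end{proof}

\section{On the loops near an iterated double normal}\label{sec:near}

From now on we assume, for a contradiction, that all periodic trajectories have
the same image. By Theorem~\ref{thm:sum} this image is a double normal $[A,B]$.
We rescale so that $e=B-A$ is a unit vector. Let $\gamma\colon\R\to[A,B]$ be the
unit speed trajectory with $\gamma(0)=A$; it has period $2$. The lengths of the
periodic trajectories are the positive even integers. Exactly one of the following
holds:
\begin{itemize}
\item[(I)] $\gamma(t_*)\in\partial\Omega$ for some $t_*\in(0,1)$;
\item[(II)] there is no such $t_*$, and there are $A',B'\in\overline K$,
arbitrarily close to $A,B$, with $|A'-B'|<1$;
\item[(III)] there is no such $t_*$, and $|A'-B'|\ge1$ for all
$A',B'\in\overline K$ close to $A,B$.
\end{itemize}
The goal of this section is the following bound on the multiplicity of a minimax
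level at which the trajectories are fixed by $G$.

\begin{prop}\label{prop:jump}
Assume {\rm(I)} or {\rm(II)}. For all $m\ge1$ and $\varepsilon\in(0,1)$ there are
$\alpha>0$ and $p_0$ such that, if $p\ge p_0$,
\[
c_k=2pm\qquad\text{and}\qquad n+2k\le(1+\alpha)\,2pm,
\]
then $c_{k+\lceil\varepsilon p\rceil}>2pm$.
\end{prop}

\subsection{A tube around the iterates}
To study an even level $N$ we take $L=N$. Then $\Sigma^N=\{y\in\Sigma:E(y)<N\}$,
and the trajectories of length $N$ form the circle
$\mathcal O=\{\gamma(\cdot-\vartheta):\vartheta\in\R/2\Z\}$. Put
\[
f(y)=\frac1N\int_0^N\big(y(t)\cdot e\big)\exp(-\pi i t)\,dt,
\]
so that $f(\gamma)=-2/\pi^2$. Where $f(y)\ne0$, define the \emph{phase}
$\theta(y)\in\R/2\Z$ by requiring that $f(y)$ and $f(\gamma(\cdot-\theta(y)))$
have the same argument, and set
\[
D(y)=\min\big\{\pi^{-2},\ \|y-\gamma(\cdot-\theta(y))\|_\infty\big\}.
\]
Set $D=\pi^{-2}$ where $f=0$. The function $D$ is continuous and invariant under
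time shifts, and $D\le C_1\dist_\infty(\cdot,\mathcal O)$ with $C_1$ independent
of $N$.

When $D(y)$ is small we describe $y$ in the time coordinate in which its phase is
zero. This coordinate is defined up to an even integer. The integer times, and the
intervals and vector fields attached to them below, thus move continuously and
equivariantly with $y$.

Let $\nu_j=\pm e$ be the outer normal at $\gamma(j)$, $j\in\Z$. Fix
$\eta\in(0,1/8)$ such that $\gamma(t)\in\Omega$ for $0<\dist(t,\Z)\le2\eta$, and
call $I_j=(j-\eta,j+\eta)$ a \emph{bounce arc}. Note that:
\begin{itemize}
\item[$(*)$] if $y(t)\in\overline K$ and $|t-j|\le2\eta$, then $|t-j|$ and
$|y(t)-\gamma(j)|$ tend to $0$ with $D(y)$, uniformly in $N$.
\end{itemize}
So, for a family of loops with $D$ small, whether an anchor of $\sigma$ lies in a
given bounce arc does not depend on the point chosen in the simplices containing
$\sigma$.

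The field $R_j(t)=-(\eta-|t-j|)^+\nu_j$ retracts the $j$-th bounce. We have
$\int|\dot R_j|^2=2\eta$ and $\int\dot\gamma\cdot\dot R_j=-2\eta$, while
$|\int(\dot y-\dot\gamma)\cdot\dot R_j|\le4\|y-\gamma\|_\infty$. Hence, if
$\|y-\gamma\|_\infty\le\eta/8$ and $s_j\in[0,1]$,
\begin{equation}\label{eq:retract}
\int\dot y\cdot\dot R_j\le-\tfrac32\eta,\qquad
E\Big(y+\sum_js_jR_j\Big)\le E(y)-\eta\sum_js_j.
\end{equation}

\subsection{Lowering a family inside the tube}
Retracting bounces only lowers families of dimension less than about $N$. In cases
(I) and (II) one can go beyond this by a fixed proportion.

\begin{lem}\label{lem:coarse}
Assume {\rm(I)} or {\rm(II)}. There is $\rho_0>0$ such that for every $\beta>0$
there are $\alpha>0$ and $N_0$ with the following property. Let $N\ge N_0$ be a
multiple of $2p$. Let $F\colon Y\to\Sigma$ be an equivariant map from a
$G$-complex of dimension at most $(1+\alpha)N$, with $D\circ F<\rho_0$ and
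$E\circ F\le N+1$. Let $Y_1$ be a compact invariant set on which
$E\circ F\le(1-\beta)N$. Then there is an equivariant map
$\widetilde F\colon Y\to\Sigma^N$ that agrees with $F$ on $Y_1$.
\end{lem}

\begin{proof}
\emph{Step 1: auxiliary fields.} Below, $y$ is a loop with $D(y)<\rho_0$. We take
$\rho_0\le\eta/16$, and the fields of this step will have supremum norm at most
$\eta/16$. Thus \eqref{eq:retract} still applies after they are added.

In case (I), let $P$ be a piecewise affine field supported in $[\eta,1-\eta]$ with
$\gamma(t_*)+P(t_*)\in K$. Let $P_j$ be its translate by an even integer $j$. If
$P$ is small, and then $\rho_0$ is small enough,
\[
(y+P_j)(j+t_*)\in K,\qquad E(y+rP_j)\le E(y)+\eta/24\quad(0\le r\le1).
\]

In case (II), choose $A',B'\in K$ very close to $A,B$ with $|A'-B'|<1$. Choose
short paths $a_j\colon[0,1]\to\R^n$, depending only on the parity of $j$, with
these properties: $a_j$ starts at $0$ with a segment in the direction $\nu_j$;
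$\gamma(j)+a_j(r)\in K$ for $r>0$; and $\gamma(j)+a_j(1)$ is $A'$ or $B'$. Then
\begin{equation}\label{eq:keep}
x+a_j(r)\in K\quad\text{for all $r$, if $x\in K$ is close enough to $\gamma(j)$.}
\end{equation}
For small $r$ this holds because $\phi$ increases along $\nu_j$, and for the other
values by compactness.

Given $\eta_1\in(0,\eta)$ and $\mathbf r=(r_j)\in[0,1]^N$, let $S_{\mathbf r}$
equal $a_j(r_j)$ on $[j-\eta_1,j+\eta_1]$ and be affine in between. Put
$\Delta=a_{j+1}(r_{j+1})-a_j(r_j)$. Adding $S_{\mathbf r}$ to $y$ changes the
energy on the leg $[j,j+1]$ by
\[
2\,\nu_{j+1}\cdot\Delta+\frac{|\Delta|^2}{1-2\eta_1}+O(\rho_0|\Delta|).
\]
This is zero if $r_j=r_{j+1}=0$. If $r_j=r_{j+1}=1$, it equals
$|A'-B'|^2-1+O(\eta_1+\rho_0)$, so it is at most $-g$ for some $g>0$ once $\eta_1$
and $\rho_0$ are small. On all other legs, which we call \emph{mixed}, it is at
most $\eta/24$, because the paths are short. Finally we decrease $\rho_0$ so that
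$y$ meets $K$ only within $\eta_1$ of integer times, at points to which
\eqref{eq:keep} applies.

\smallskip
\emph{Step 2: the new map.} Let $\alpha=\min\{\beta,1/10\}$, let $N$ be large,
and choose anchors for $F$. Call $\sigma$ \emph{sparse} if at least $\alpha N$
bounce arcs contain no anchor of $\sigma$, and \emph{dense} otherwise. A dense
simplex has dimension greater than $(1-\alpha)N-1$, so a flag contains at most
$3\alpha N$ dense simplices. A dense simplex has fewer than $2\alpha N+1$ anchors
outside the bounce arcs. We can therefore choose for it, equivariantly, an even
time $j_\sigma$ such that $[j_\sigma+\eta,j_\sigma+1-\eta]$ contains none of its
anchors.

Let $\chi\colon Y\to[0,1]$ be continuous and invariant, equal to $0$ on $Y_1$ and
to $1$ where $E\circ F\ge(1-\beta/2)N$. Define
\[
\tau_\sigma(x)=\chi(x)\,\frac{\lambda_\sigma(x)}{\max_{\sigma'}\lambda_{\sigma'}(x)}.
\]
Let $s_j^0$ be the maximum of $\tau_\sigma$ over the sparse $\sigma$ with no
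anchor in $I_j$; empty maxima are zero. In the formulas below, $\sigma$ runs over
the dense simplices. In case (I) put
\[
r_j=\max_{j_\sigma=j}\,\min\{1,2\tau_\sigma\},\qquad
s_j=\max\big\{s_j^0,\ \max_\sigma\,(2\tau_\sigma-1)^+\big\},
\]
\[
\widetilde F=F+\sum_{j\text{ even}}r_jP_j+\sum_js_jR_j.
\]
In case (II) put
\[
r_j=\max_\sigma\,\min\big\{1,\big(\tau_\sigma N-\dist(j,j_\sigma)\big)^+\big\},
\qquad s_j=s_j^0,\qquad
\widetilde F=F+S_{\mathbf r}+\sum_js_jR_j.
\]
The map $\widetilde F$ is continuous and equivariant, and it equals $F$ on $Y_1$.

\smallskip
\emph{Step 3: $\widetilde F(x)$ meets $K$.} Let $t\in T_{\sigma(x)}$. By
\eqref{eq:flag}, if $t\in I_j$ then $s_j^0=0$. In case (II) it follows from
\eqref{eq:keep} that $\widetilde F(x)(t)\in K$. In case (I), if some dense
$\sigma$ has $\tau_\sigma\ge1/2$, then $\widetilde F(x)(j_\sigma+t_*)\in K$.
Otherwise all the added fields vanish at $t$.

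\smallskip
\emph{Step 4: the energy.} In case (I), at most $3\alpha N$ of the $r_j$ are
nonzero. In case (II), the profile defined by a single $\sigma$ has at most four
mixed legs, and a leg that is mixed for $\mathbf r$ is mixed for one of these
profiles. So there are at most $12\alpha N$ mixed legs. In both cases
\eqref{eq:retract} gives
\[
E(\widetilde F(x))\le E(F(x))+\tfrac12\eta\alpha N-\eta\sum_js_j.
\]
If $\chi(x)<1$, this is less than $N$ because $\alpha\le\beta$. If $\chi(x)=1$,
then $\tau_\sigma(x)=1$ for some $\sigma$. If $\sigma$ is sparse, or if we are in
case (I), then $\sum s_j\ge\alpha N$, and the energy is at most
$N+1-\eta\alpha N/2$. Otherwise all the $r_j$ equal $1$, and the energy is at most
$N+1-gN$. For large $N$ both bounds are less than $N$.
\end{proof}

\subsection{Descents near the boundary of the tube}
Lemma~\ref{lem:coarse} needs a margin proportional to $N$ on the edge of the
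family. Long pieces of nonperiodic trajectories near $\gamma$ could prevent us
from gaining it. We remove them by imposing $\varepsilon p$ conditions on Fourier
coefficients.

\begin{lem}\label{lem:slack}
Let $m\ge1$ and $\varepsilon\in(0,1)$. For every sufficiently small $\rho>0$ there
are $\alpha,\kappa>0$ and $p_0$ such that, for $p\ge p_0$ and $N=2pm$, the set
$\{D<2\rho\}$ is the union of two open invariant sets $\mathcal G$ and
$\mathcal H$ with the following properties:
\begin{itemize}
\item[(i)] $u^{\lceil\varepsilon p\rceil}$ vanishes on $\mathcal H$;
\item[(ii)] if $y\in\mathcal G$, $D(y)\ge\rho/2$, $E(y)\le N+1$, and $T$ is a
$\kappa$-anchor set of $y$ with at most $(1+\alpha)N+1$ points, then $(y,T)$ has a
$\kappa$-descent.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: the return map.} Let $q_*=(\gamma(\frac13),\gamma(\frac23))$. For
$q\in\R^{2n}$ near $q_*$, consider the motion whose positions at times
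$\frac13,\frac23$ are given by $q$, and which is reflected by small pieces of
$\partial\Omega$ around $A$ and $B$, ignoring the rest of the boundary. We call it
a \emph{model motion}. Let $\Pi(q)$ be the pair of its positions at times
$2m+\frac13$ and $2m+\frac23$. The boundary is $C^2$ and is hit transversally, so
$\Pi$ is $C^1$. Write $\Pi=\Pi_0+Q$, where $\Pi_0=d\Pi(q_*)$.

Put $\omega=\exp(2\pi i/p)$. Choose an open subset $\mathcal B$ of the unit circle
that contains the eigenvalues of $\Pi_0$ of modulus one, and that contains at most
$\varepsilon p/(4nm)$ powers of $\omega$ for large $p$. Let $C_2$ bound the norm
of $(\lambda-\Pi_0)^{-1}$ for unit complex numbers $\lambda\notin\mathcal B$. We
take $\rho\le\eta/16$ so small that $Q$ has Lipschitz constant at most $1/(2C_2)$
on the ball of radius $3\rho$ about $q_*$.

\smallskip
\emph{Step 2: the two sets.} Let $M=pm$. For $D(y)<2\rho$ choose a lift
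$\theta\in\R$ of the phase, and for $k\in\Z_M$ set
\[
q_k=\big(y(\theta+2k+\tfrac13),\ y(\theta+2k+\tfrac23)\big),\qquad
h_k=\Big(\max_{t\in[2k,2k+2]}|y(\theta+t)-\gamma(t)|-\tfrac\rho4\Big)^+.
\]
The coefficients
\[
\hat q_j=\frac1M\sum_kq_k\exp\Big(-\frac{2\pi ij\,(k+\theta/2)}M\Big),
\]
and likewise $\hat h_j$, do not depend on the lift. They are continuous in $y$,
and the generator of $G$ multiplies them by $\omega^j$.

Let $\mathcal J$ be the set of $j\in\{1,\dots,M\}$ with $p\nmid j$ and
$\omega^j\in\mathcal B$, and let $r_1=\lfloor\varepsilon p/2\rfloor$. The vectors
$\hat q_j$, $j\in\mathcal J$, and the numbers $\hat h_1,\dots,\hat h_{r_1}$ make up
at most $\varepsilon p$ complex functions, of nonzero weights. Let $\mathcal H$ be
the set where they do not all vanish. Then (i) holds.

Let $\mathcal G$ be the open set where $\sum_{j\in\mathcal J}|\hat q_j|^2<1/p$
and, in addition, either $D(y)<\rho/2$ or at least $r_1$ of the $h_k$ are
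positive. If $\hat h_1=\dots=\hat h_{r_1}=0$ and $(h_k)\ne0$, then more than $r_1$
of the $h_k$ are nonzero, by the Vandermonde determinant. Hence
$\mathcal G\cup\mathcal H=\{D<2\rho\}$.

\smallskip
\emph{Step 3: loops without descent are almost trajectories.} Suppose that (ii)
fails for every choice of $\alpha,\kappa,p_0$. Along a sequence $p\to\infty$ we
get $\kappa_p\to0$, loops $y\in\mathcal G$ with $D(y)\ge\rho/2$ and
$E(y)\le N+1$, and $\kappa_p$-anchor sets $T$ with $\#T\le N+o(N)$, such that
$(y,T)$ has no $\kappa_p$-descent. Shift time so that $\theta=0$.

Only $o(N)$ bounce arcs contain no point of $T$. Otherwise, by
\eqref{eq:retract}, the sum of the corresponding $R_j$ would be a
$\kappa_p$-descent along a subsequence. Consider the windows
\[
J_k=[\,2mk+\tfrac14,\ 2m(k+1)+\tfrac34\,],\qquad k\in\Z_p.
\]
In view of the bound on $\#T$, all but $o(p)$ of them are \emph{regular}: they
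contain exactly one point of $T$ in each of their bounce arcs, and no other point
of $T$.

Let $\mathcal T$ be the compact set of model motions on $J_0$ that lie in
$\overline\Omega$ and are within $2\rho$ of $\gamma$. We identify each window with
$J_0$. Consider a billiard trajectory on $J_0$, within $2\rho$ of $\gamma$, with
at most one bounce in each closed bounce arc and none elsewhere. For small $\rho$
it must bounce in each arc, and by $(*)$ it belongs to $\mathcal T$. So
Proposition~\ref{prop:PS} has the following consequence. For all $\epsilon,C>0$
there is $\kappa'>0$ such that, for large $p$, any regular window on which $y$ has
energy at most $C$ and uniform distance at least $\epsilon$ from $\mathcal T$
carries a $\kappa'$-descent.

There are only $o(p)$ such windows. Indeed, if there were $\mu p$ of them along a
subsequence, with $\mu>0$, we could select a third of them that are pairwise
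disjoint. Adding their descents would give a $(\kappa'\mu/3)$-descent for $(y,T)$.
Moreover, at most $2(N+1)/C$ windows have energy greater than $C$. Since
$\epsilon$ and $C$ are arbitrary, we conclude that
\begin{equation}\label{eq:most}
\text{on all but $o(p)$ windows, $y$ is uniformly $o(1)$-close to $\mathcal T$.}
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Put $v_k=q_{mk}$ for $k\in\Z_p$. Let $\bar v$ be the
mean of this sequence, and let $\|\cdot\|$ be the root mean square norm. By
\eqref{eq:most},
\[
v_{k+1}-\Pi_0v_k=Q(v_k)+\epsilon_k,\qquad\text{with }\|(\epsilon_k)\|\to0.
\]
The $j$-th Fourier coefficient of $(v_k)$ is the sum of the $m$ coefficients
$\hat q_{j'}$ with $j'\equiv j$ modulo $p$. As $y\in\mathcal G$, the modes $j\ne0$
with $\omega^j\in\mathcal B$ contribute $o(1)$ to $\|v-\bar v\|$. On the other
nonzero modes we invert $\omega^j-\Pi_0$. Parseval's identity gives
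\[
\|v-\bar v\|\le C_2\,\|Q(v)-Q(\bar v)\|+o(1)\le\tfrac12\|v-\bar v\|+o(1).
\]
Thus $\|v-\bar v\|\to0$. Along a subsequence $\bar v\to v_\infty$, and then
$\Pi(v_\infty)=v_\infty$. By \eqref{eq:most}, the model motion of $v_\infty$
belongs to $\mathcal T$, and $y$ is $o(1)$-close to it on all but $o(p)$ windows.

This motion is a periodic billiard trajectory in $\overline\Omega$, with $2m$
bounces in time $2m$. By our standing assumption it is $\gamma(\cdot-\vartheta)$
for some $\vartheta$. Then $f(y)\to f(\gamma(\cdot-\vartheta))$, and since $y$ has
phase zero, $\vartheta=0$. Hence only $o(p)$ of the $h_k$ are positive. But at
least $\lfloor\varepsilon p/2\rfloor$ of them are, because $y\in\mathcal G$ and
$D(y)\ge\rho/2$. This contradiction proves (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:jump}}
Choose $\rho$ as in Lemma~\ref{lem:slack}, with $3C_1\rho<\rho_0$, and let
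$\kappa\le1$ be given by that lemma. Put $s=\min\{\rho,s_0(\kappa,2,\phi)\}$ and
$\beta=s\kappa/4$. Let $\alpha$ be the smaller of the constants provided by
Lemmas~\ref{lem:coarse} and~\ref{lem:slack}. Let $p$ be large, $N=2pm$ and
$r=\lceil\varepsilon p\rceil$.

Suppose that $c_k=c_{k+r}=N$ and $n+2k\le(1+\alpha)N$. By
Corollary~\ref{cor:def}, $z_{k+r}$ dies in
\[
X=\Sigma^N\cup\{y\in\Sigma:\ D(y)<\rho/2,\ E(y)<N+1\}.
\]
This set is the union of $X_1=X\cap(\mathcal G\cup\{D>\rho\})$, which contains
$K$, and $X\cap\mathcal H$. By Lemma~\ref{lem:cap}, $z_k$ dies in $X_1$. So there
is an equivariant map $F\colon(Y,Y_0)\to(X_1,K)$, with $\dim Y\le n+2k$, such that
$z_k$ is the image of a class of $Y_0$ that dies in $Y$. Write $D_F=D\circ F$.

By Lemma~\ref{lem:slack}(ii) we can apply Lemma~\ref{lem:def} with
\[
Y_2=\{\rho/2<D_F<\rho\},\qquad Y_1=\{0.6\rho\le D_F\le0.9\rho\}.
\]
The map $F_s$ equals $F$ on $Y_0$, has $E\circ F_s\le N+1$, and sends
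$\{D_F\ge\rho/2\}$ into $\Sigma^N$. On $Y_1$ we have $E\circ F_s\le(1-\beta)N$.
Where $D_F\le\rho$, Lemma~\ref{lem:def}(ii) gives
$\dist_\infty(F_s,\mathcal O)\le\rho+2s\le3\rho$, and hence $D\circ F_s<\rho_0$.

Let $Y'$ be the union of the closed simplices that meet $\{D_F\le0.7\rho\}$.
After subdivision, $D_F\le0.9\rho$ on $Y'$, so the frontier of $Y'$ lies in $Y_1$.
Apply Lemma~\ref{lem:coarse} to $F_s|_{Y'}$ and $Y'\cap Y_1$, and extend the
resulting map by $F_s$. We obtain an equivariant map $Y\to\Sigma^N$ that equals
$F$ on $Y_0$. Thus $z_k$ dies in $\Sigma^N$, which contradicts $c_k=N$.\qed

\section{Proof of Theorem~\ref{thm:main}}

We keep the assumption and the notation of Section~\ref{sec:near}, and we exclude
the three cases.

\subsection{Cases (I) and (II)}
Fix an integer $m_0\ge R/2$, with $R$ as in Lemma~\ref{lem:bound}. Let
$\alpha(m,\varepsilon)$ be the constant of Proposition~\ref{prop:jump}. Choose
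$\varepsilon_{m_0},\varepsilon_{m_0-1},\dots,\varepsilon_1\in(0,1)$, in this
order, so that
\begin{equation}\label{eq:eps}
\varepsilon_1+\dots+\varepsilon_{m-1}<\alpha(m,\varepsilon_m)
\qquad(1\le m\le m_0).
\end{equation}
Let $p$ be a large prime, and let $\mathsf n(M)$ be the number of indices $k$ with
$c_k\le2M$. All the $c_k$ are positive even integers. By Lemma~\ref{lem:bound},
$\mathsf n(0)=0$ and $\mathsf n(pm_0)=\infty$. If $p\nmid M$, the trajectories of
length $2M$ form one circle without fixed points of $G$, so
$\mathsf n(M)\le\mathsf n(M-1)+1$ by Lemma~\ref{lem:LS}.

We claim that
\[
\mathsf n(pm)\le pm+\sum_{i\le m}\lceil\varepsilon_ip\rceil
\qquad(0\le m\le m_0).
\]
Assume this for $m-1$, and put $k=\mathsf n(pm-1)$. Then
$k\le pm+\sum_{i<m}\lceil\varepsilon_ip\rceil$. By \eqref{eq:eps}, for large $p$
we have $n+2k\le(1+\alpha(m,\varepsilon_m))\,2pm$. Either $c_k>2pm$, or $c_k=2pm$
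and Proposition~\ref{prop:jump} applies. In both cases
$\mathsf n(pm)\le k+\lceil\varepsilon_mp\rceil$, which proves the claim. For
$m=m_0$ it contradicts $\mathsf n(pm_0)=\infty$.

\subsection{Case (III)}
Here we use the trivial group. A pair of points of $\overline K$ close to $(A,B)$
and at distance exactly $1$ is a local minimum of the distance. It spans a double
normal, which lies in $\overline\Omega$ since $[A,B]$ has no grazing contact. So
the pair is $(A,B)$. Hence there are small disjoint closed balls $U_A,U_B$,
centered at $A,B$, such that $(A,B)$ is the unique minimum point of the distance
on $(\overline K\cap U_A)\times(\overline K\cap U_B)$.

\begin{lem}\label{lem:disc}
The set $\overline K$ is disconnected.
\end{lem}

\begin{proof}
Suppose not; then $K$ is connected too. For small $\delta>0$ put $A^+=A-\delta e$
and $B^+=B+\delta e$. Consider the loops that run back and forth, at constant
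speed, along a subsegment of $[A^+,B^+]$. Let the subsegment grow from $\{A^+\}$
to $[A^+,B^+]$ and then shrink to $\{B^+\}$. Return to $A^+$ through constant
loops in $K$. This defines a $1$-cycle $\Gamma$ in $\Sigma^{2+5\delta}$, which
bounds in $\Sigma$ by Lemma~\ref{lem:contr}. Every periodic trajectory with at
most three bounces has length $2$. By Corollary~\ref{cor:def}, $\Gamma$ therefore
bounds in $\Sigma^{2+6\delta}$.

Let $\chi_A\ge0$ be a continuous function on $\R^n$ that is positive exactly on
$K\cap\operatorname{int}U_A$, and put $\mu_A(y)=\max(\chi_A\circ y)$. Define
$\mu_B$ in the same way, and let
$\mathcal W=\{y\in\Sigma^{2+6\delta}:\mu_A(y)>0,\ \mu_B(y)>0\}$. A loop in the
closure of $\mathcal W$ in $\Sigma^{2+6\delta}$ visits both
$\overline K\cap U_A$ and $\overline K\cap U_B$. For small $\delta$, uniqueness of
the minimum and the bound on its length confine it to a thin neighborhood of
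$[A,B]$. There it can meet $K$ only in the interiors of the two balls, so
$\mu_A+\mu_B>0$.

It follows that $\mu_B/(\mu_A+\mu_B)$, on $\mathcal W$, extends by zero to a
continuous map $\Sigma^{2+6\delta}\to\R/\Z$. This map has degree one on $\Gamma$,
a contradiction.
\end{proof}

Let $K_A$ be the component of $\overline K$ that contains $A$. A shortest segment
from $K_A$ to $\overline K\setminus K_A$ is a double normal, so it is $[A,B]$. The
signed distance $\Phi$ from $K_A$, negative inside $K_A$, is thus a $1$-Lipschitz
function with $\Phi<0$ on $K\cap K_A$ and $\Phi>1$ on $K\setminus K_A$.

Let $\Sigma_1^c$ be the analogue of $\Sigma^c$ for the interval
$(0,1)\subset\R$. Define $\iota(s)=A+\psi(s)e$, where $\psi$ is smooth,
nondecreasing, $1$-Lipschitz, equal to the identity near $[0,1]$, and has its
values in a small neighborhood of $[0,1]$. Composition with $\iota$ maps
$\Sigma_1^c$ to $\Sigma^c$.

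Let $N$ be the infimum of the $c$ such that $z$ dies in $\Sigma^c$. As in
Lemma~\ref{lem:bound}, $N$ is the length of a periodic trajectory, and $z$ does
not die in $\Sigma^N$.

\begin{lem}\label{lem:line}
There is $S\in H_{n-1}(\Sigma_1^N)$ with $z=\iota_*S$ in $H_{n-1}(\Sigma^N)$.
\end{lem}

\begin{proof}
Take $L=N$. Let $W$ be the piecewise affine field equal to $\nu_j$ on each $I_j$
and affine in between. Fix $\lambda>0$ small, depending on $N$, and then
$\rho\ll\lambda$. By Corollary~\ref{cor:def} and the Mayer--Vietoris sequence, $z$
is homologous in $\Sigma^N$ to a cycle carried by a map
$F\colon Y\to\Sigma^N\cap\{D<\rho\}$.

Choose anchors; they all lie in bounce arcs. By (III), a loop in $\{D<\rho\}$ that
meets $K$ in every bounce arc has length at least $N$. So for each simplex
$\sigma$ some bounce arc contains no anchor of $\sigma$. Let $s_j(x)$ be the
maximum of $\lambda_\sigma(x)/\max_{\sigma'}\lambda_{\sigma'}(x)$ over the
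$\sigma$ with no anchor in $I_j$, and put $V=\sum s_jR_j$. Then $\sum s_j\ge1$,
and $s_j=0$ on any arc containing a point of $T_{\sigma(x)}$.

Deform $y=F(x)$ in three stages, each with $0\le\tau\le1$:
\[
y+\tau V,\qquad y+V+\tau\lambda W,\qquad (1-\tau)y+\tau\gamma+V+\lambda W.
\]
In the first two stages the anchors in $T_{\sigma(x)}$ stay in $K$. In the third,
if $s_j=0$, the point at time $j$ is within $\rho$ of $\gamma(j)+\lambda\nu_j$, so
it lies in $K$. By \eqref{eq:retract} and the convexity of $E$, the energy is at
most $E(y)$ in the first stage, and at most $N+O(\lambda N)-\eta<N$ in the other
two. The final loops lie on the line through $A$ and $B$, within $\lambda$ of
$[A,B]$. Hence they come from $\Sigma_1^N$.
\end{proof}

We now apply $\Phi$ to the homology between $z$ and $\iota_*S$. Only a compact
family of loops is involved, so we may replace $\Phi$ by a uniformly close smooth
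$1$-Lipschitz function. Composition with it maps this family continuously into
$\Sigma_1^N$. The function $\Phi\circ\iota$ is $1$-Lipschitz and preserves each of
the half-lines $(-\infty,0)$ and $(1,\infty)$. Its linear homotopy to the identity
shows that $\Phi_*\iota_*S=S$. On the other hand, $\Phi_*z$ is a cycle of constant
loops in a half-line, of dimension $n-1\ge1$, so it vanishes. Therefore $S=0$, and
$z$ dies in $\Sigma^N$. This contradiction excludes case (III) and completes the
proof of Theorem~\ref{thm:main}.\qed

\end{document}
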